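\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\def\shc{\mathcal{C}}
\def\shd{\mathcal{D}}
\def\she{\mathcal{E}}
\def\shl{\mathcal{L}}
\def\shm{\mathcal{M}}
\def\shn{\mathcal{N}}
\def\sho{\mathcal{O}}
\def\sha{\mathcal{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Condition $(\Psi)$ and temperate solutions of overdetermined systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

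\begin{abstract}
We give a necessary and sufficient geometric condition for the
microlocal solution complex of an analytic overdetermined system with
simple characteristics to be concentrated in the degree given by the
index of its Levi form. The Levi form and the real characteristic set
may degenerate in any way. The condition is the same for
hyperfunctions, distributions and smooth functions. In particular, we
characterize the systems for which the microlocal Poincar\'e lemma
holds. This extends Tr\'epreau's theorem on the Nirenberg--Treves
condition $(\Psi)$ from one equation to any number of equations, and
to solutions with growth conditions. The proof uses the ind-sheaf of
temperate holomorphic functions.
\end{abstract}

\tableofcontents

\section{Introduction}

Ind-sheaves \cite{KS01} and their microsupport \cite{KS03} bring
temperate growth within the reach of microlocal sheaf theory. For a
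$\shd$-module regular along an involutive vector subbundle $V$,
A.~R.~Martins \cite{M} showed that the ind-sheaf of temperate solutions
is regular along $V$, and recovered the propagation theorem of
\cite{KMS}. For holonomic modules, Y.~Ito and R.~Sakamoto \cite{IS}
have recently proved that regularity of this ind-sheaf characterizes
regularity of the module. Outside the holonomic case, these results say
that distribution solutions of a regular system obey the same
propagation estimates as hyperfunction solutions. They do not say when
solutions exist, which is the question studied here.

Let $M$ be a real analytic manifold of dimension $n$, $X$ a
complexification and $p\in T^*_MX$ a non-zero covector. Let
$V\subset T^*X$ be a regular involutive manifold of codimension $d$
through $p$, and $\shm$ a microdifferential system with simple
characteristics along $V$. Examples are given by analytic operators of
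principal type, by involutive systems of independent analytic complex
vector fields, and in particular by the tangential Cauchy--Riemann
equations of analytic CR manifolds. Denote by
$$E^j,\qquad E^j_t,\qquad E^j_\infty$$
the $\Ext^j$ groups of $\shm$ at $p$ with values in the microfunctions
defined by hyperfunctions, distributions and smooth functions,
respectively. For $j=1$ they are the obstructions to solving the
inhomogeneous system under its compatibility conditions. Let $q$ be the
number of negative eigenvalues of the Levi form of $V$ at $p$. It is
classical that $E^j=0$ for $j<q$.

The groups $E^j$, $j>q$, vanish when the Levi form is non-degenerate
(Sato, Kawai and Kashiwara \cite{SKK}), and more generally under the
cleanness and constancy hypotheses of Kashiwara and Schapira
\cite{KS85}. Necessary and sufficient conditions are known for the
extreme values of $d$. For $d=1$, Tr\'epreau \cite{Tp} proved that
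$E^1=0$ is equivalent to the Nirenberg--Treves condition $(\Psi)$.
Dencker proved that this condition gives solvability in distributions,
even for smooth symbols \cite{D1}, and treated square systems with
constant characteristics \cite{D2}. For $d=n-1$, homological criteria
are known for Treves' model \cite{Tr} and for systems of vector fields
\cite{CT,ChT}. We know of no such criterion for general systems of
intermediate codimension.

Our criterion is as follows. A suitable complex contact transformation
turns $\shm$ into the de Rham system along the fibers of a projection
$\C^n\to Y=\C^{n-d}$, and $T^*_MX$ into the conormal bundle of a
strictly pseudoconvex domain
$$\{s>\varphi(u,b)-|v|^2\}.$$
Here $(u,v)\in\R^{2d-q}\times\R^q$ are real coordinates on the fibers,
and $y=(b,s)\in Y$, with $s$ the imaginary part of the last coordinate.
Set $A_\ep(y)=\{|u|<\ep;\ \varphi(u,b)<s\}$, and let $U_\ep$ be the set
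of $y$ with $|b|,|s|<\ep$ and $A_\ep(y)\neq\emptyset$. We say that
$(\Psi)$ holds if for each small $\ep$ there is $\delta<\ep$ such that:
\begin{itemize}
\item the inclusions $A_\delta(y)\subset A_\ep(y)$ are zero on reduced
homology;
\item there is a pseudoconvex open set between $U_\delta$ and $U_\ep$.
\end{itemize}
The main result (Theorem \ref{T:main}) is that each of the three
properties
$$E^j=0\ \ (\forall j>q),\qquad E^j_t=0\ \ (\forall j>q),\qquad
E^j_\infty=0\ \ (\forall j>q)$$
is equivalent to $(\Psi)$. We also prove that $E^q=0$ if and only if
$E^q_t=0$ (Theorem \ref{T:low}). Hence the validity of the microlocal
Poincar\'e lemma does not depend on the class of functions, and has a
geometric characterization (Corollary \ref{C:poincare}). As another
application we get a vanishing theorem for all modules regular along
$V$.

In a single degree $j\geq1$ we prove
$E^j_\infty=0\Leftrightarrow E^j_t=0\Rightarrow E^j=0$. We do not know
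whether the last implication can be reversed for an individual $j>q$.
All our statements are microlocal at the point $p$.

Several ideas come from earlier work. The passage to a strictly
pseudoconvex domain is the one used by Tr\'epreau (see also
\cite[Ch.~VII]{H2}), in connection with Suzuki's theorem on the
equation $\partial h/\partial z_1=g$ \cite{Su}. Direct images along the
leaves appear in \cite{KS85} and, with growth conditions, in
\cite{KMS,M}. The first half of $(\Psi)$ is modelled on Treves'
condition, and our use of Koszul complexes follows Laufer \cite{L} and
H\"ormander \cite{H3}. The main point is that vanishing in
hyperfunctions forces the direct image to reduce, as the neighborhoods
shrink, to the constant sheaf on a pseudoconvex open set. That set need
not be subanalytic, but $L^2$ estimates apply to it, and the ind-sheaf
formalism takes care of the growth along the leaves.

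\section{Notations and review}

We follow \cite{KS90} for sheaves and \cite{KS01} for ind-sheaves.
Homology is taken with complex coefficients.

\medskip
\noindent\textbf{Geometry.} We write $(z;\zeta)$ for coordinates on
$T^*X$, $\omega=d\zeta\wedge dz$, and $(x;i\xi)$ for the points of
$T^*_MX$. A complex covector is identified with its real part. The
manifold $V$ is complex, conic and involutive, and \emph{regular} means
that $\zeta\,dz$ does not vanish on $T_pV$. We have $1\leq d\leq n-1$.
Let $a_1,\dots,a_d$ be homogeneous equations of $V$ with independent
differentials, regarded on $T^*_MX$ as functions of $(x,\xi)$. The
\emph{Levi form} of $V$ at $p$ is the Hermitian matrix
$$\frac1{2i}\{a_j,\bar a_k\}(p),\qquad
\{a,a'\}=\partial_\xi a\cdot\partial_xa'-\partial_xa\cdot\partial_\xi a'.$$
The \emph{index} of a Hermitian or real quadratic form is its number of
negative eigenvalues. The index of the Levi form is denoted by $q$.

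\medskip
\noindent\textbf{Microfunctions.} Let $\she$ and $\shc$ be the stalks
at $p$ of the sheaves of finite order microdifferential operators and
of microfunctions. Let $\shc^t\subset\shc$ be the submodule of classes
of distributions, and $\shc^\infty\subset\shc^t$ that of classes of
distributions whose $C^\infty$ wave front set does not contain $p$. The
symbol $*$ stands for $t$, for $\infty$ or for no symbol.

A module $\shm$ has \emph{simple characteristics} along $V$ if, near
$p$, it is the quotient of $\she_X$ by a coherent left ideal whose
symbol ideal is the reduced ideal of $V$. We set
$$E^j_*=\Ext^j_{\she}(\shm_p,\shc^*).$$
If a quantized contact transformation takes $V$ to
$\{\zeta_1=\dots=\zeta_d=0\}$, it takes $\shm$ to a module isomorphic
to
\begin{equation}\label{E:L}
\shl=\she/(\she\,\partial_{z_1}+\dots+\she\,\partial_{z_d}).
\end{equation}
See \cite[Ch.~II, \S5]{SKK} or \cite[Ch.~I]{S}.

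\medskip
\noindent\textbf{Contact transformations.} Let
$\Omega=\{\rho>0\}\subset\C^n$ have a strictly pseudoconvex real
analytic boundary near $0\in\partial\Omega$, with $d\rho(0)\neq0$. Let
$\sha=\varinjlim\sho(\Omega\cap B)$, where $B$ runs over the
neighborhoods of $0$. Let $\sha^t$ be the subspace of germs which are
$O(\rho^{-N})$ for some $N$, and $\sha^\infty$ that of germs which are
smooth up to the boundary. We use the following known result.

\begin{theorem}\label{T:qct}
Let $\chi$ be a germ at $p$ of a complex homogeneous symplectic
transformation taking $T^*_MX$ to the exterior conormal bundle of
$\Omega$, with $\chi(p)$ above $0$. There are a quantization of $\chi$
and a compatible isomorphism $T:\shc\to\sha/\sho_{\C^n,0}$. It takes
$\shc^*$ onto $\sha^*/\sho_{\C^n,0}$.
\end{theorem}

For $\shc$ see \cite{K} and \cite[Ch.~XI]{KS90}, and for $\shc^t$ see
\cite[Ch.~5]{A}. For $\shc^\infty$, recall that one may take
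$Tu(z)=\int k(z,x)^{-1}u(x)\,dx$, where the hypersurface $\{k=0\}$
generates $\chi$. Followed by the boundary value on $\partial\Omega$,
this is a Fourier integral operator with complex phase, and $T^*T$ is a
pseudodifferential operator elliptic at $p$ \cite{MS,B}. So, for a
distribution $u$, the function $Tu$ is smooth up to the boundary near
$0$ if and only if $p\notin WF(u)$. This last fact is needed only for
the assertions about $E^j_\infty$.

\medskip
\noindent\textbf{Sheaves.} We shall use twice a standard consequence of
the truncation triangles:
\begin{itemize}
\item[(N)] in a derived category, a composite of $k$ morphisms which
are zero on cohomology, between objects concentrated in the same $k$
consecutive degrees, is zero.
\end{itemize}

\noindent\textbf{Ind-sheaves.} Let $\sho^t$ be the complex of
ind-sheaves of temperate holomorphic functions, and let
$\sho^\natural$ denote either $\sho$ or $\sho^t$. We recall the
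following from \cite[Ch.~7]{KS01}. The complex $\sho^t$ is in degrees
$\geq0$, and $H^0\sho^t\subset\sho$. If $U\subset\C^m$ is bounded, open
and subanalytic, then $R\Gamma(U;\sho^t)=\RHom(\C_U,\sho^t)$ is
computed by the Dolbeault complex of temperate smooth forms on $U$. Its
inclusion in the Dolbeault complex of extendable currents on $U$ is a
quasi-isomorphism. We write $\sho^t(U)=H^0(U;\sho^t)$.

Let $f:X=\C^d\times Y\to Y$ be the projection. The solution complex of
$\shd_{X\to Y}$ in $\sho_X^\natural$ is $f^{-1}\sho_Y^\natural$. In the
temperate case this is \cite[Lemma 7.4.8]{KS01}, on which the
regularity theorem of \cite{M} also rests. Since $f^!\simeq
f^{-1}[2d]$, for an $\R$-constructible $F$ with compact support we have
\begin{equation}\label{E:adj}
\RHom(F,f^{-1}\sho_Y^\natural)\simeq\RHom(Rf_!F[2d],\sho_Y^\natural).
\end{equation}

\begin{lemma}\label{L:L2}
Let $U'\subset W\subset U$ be bounded open subsets of $\C^m$, with
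$U,U'$ subanalytic and $W$ pseudoconvex.

(i) The map $H^j(U;\sho^\natural)\to H^j(U';\sho^\natural)$ is zero for
$j>0$.

(ii) If $a\notin W$, there are $h_k\in\sho^t(U')$ with
$\sum(y_k-a_k)h_k=1$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
For $\sho$, (i) follows from Theorem B on $W$. Let $\delta_W$ be the
distance to the complement of $W$. Let $L^\bullet$ be the Dolbeault
complex of forms $\alpha$ on $W$ such that $\delta_W^N\alpha$ and
$\delta_W^N\bar\partial\alpha$ are square integrable for some $N$. As
$-\log\delta_W$ is plurisubharmonic, $L^\bullet$ is exact in positive
degrees \cite[Th.~4.4.2]{H1}. Since
$\delta_{U'}\leq\delta_W\leq\delta_U$, the restriction from temperate
smooth forms on $U$ to extendable currents on $U'$ factors through
$L^\bullet$. This proves (i).

The functions $(\bar y_k-\bar a_k)/|y-a|^2$ act on each $L^j$, so the
Koszul complex of $y-a$ on $L^j$ is exact. It is therefore exact on
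$H^0(L^\bullet)$, which gives (ii).
\end{proof}

\section{Condition $(\Psi)$ and solvability}

We first choose a model in which the negative directions of the Levi
form can be read on the leaves. Set $m=n-d$ and $Y=\C^m$. We write
$z=(t,y)\in\C^d\times Y$ and $y=(b,s)$, where $s=\Im y_m$ and
$b=(y_1,\dots,y_{m-1},\Re y_m)$.

\begin{lemma}\label{L:model}
There is a germ of complex homogeneous symplectic transformation $\chi$
with $\chi(p)=(0;i\,dz_n)$ such that:

(i) $\chi(V)=\{\zeta_1=\dots=\zeta_d=0\}$;

(ii) $\chi(T^*_MX)$ is the exterior conormal bundle of a strictly
pseudoconvex domain $\Omega=\{s>\Phi(t,b)\}$, with $\Phi$ real
analytic, $\Phi(0)=0$ and $d\Phi(0)=0$;

(iii) the real Hessian of $\Phi(\cdot,0)$ at $0$ has index $q$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
Let $\Theta$ be the Euler vector at $p$ and
$\Sigma=\Theta^\perp/\C\Theta$. The image $\lambda$ of
$T_p(T^*_MX)\cap\Theta^\perp$ is a real form of the symplectic space
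$\Sigma$, Lagrangian for $\Re\omega$. Let $\sigma$ be the corresponding
conjugation, and consider the Hermitian form $h(w)=-\omega(w,\sigma w)$.
As $V$ is regular, $(T_pV)^\perp$ projects onto an isotropic subspace
$N\subset\Sigma$ of dimension $d$. On the Hamiltonian vector of
$a=\sum c_ja_j$, the form $h$ takes the value $\frac1i\{a,\bar a\}(p)$.
So $h|_N$ has index $q$.

Call a complex Lagrangian subspace $\ell$ \emph{negative} if $h|_\ell$
is negative definite. These subspaces form a non-empty open set. Since
$h$ vanishes on $\lambda$, we have $\Sigma=\ell\oplus\lambda$ for such
an $\ell$. Set $Q_\ell(w)=\Re\omega(w',w)$, where $w'\in\ell$ is
determined by $w+w'\in\lambda$. This real quadratic form depends
continuously on $\ell$.

Choose a Lagrangian complement of $\ell$, and symplectic coordinates
$(z,\eta)$ in which $\ell=\{z=0\}$ and the complement is $\{\eta=0\}$.
Then $\lambda$ is the graph $\eta=\partial Q/\partial z$ of a real
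quadratic form $Q$, say $\eta=H\bar z+Az$ with $H$ Hermitian and $A$
symmetric. The matrix $H$ is invertible because $\lambda$ is a real
form, and $h(0,\eta)=-\eta\cdot\overline{H^{-1}\eta}$. Hence $H>0$.
After a linear change of $z$ we have $H=1$, and
\begin{equation}\label{E:forms}
h(z,0)=|z|^2-|Az|^2,\qquad Q_\ell(z,0)=Q(z)=|z|^2+\Re({}^tzAz).
\end{equation}
A unitary change of $z$ makes $A$ diagonal with non-negative entries.
Thus the index of $Q$ is the number of singular values of $A$ greater
than $1$.

Let $N_-\subset N$ be a $q$-dimensional subspace on which $h$ is
negative definite. Then $\Sigma_1=N_-\oplus\sigma N_-$ and its
symplectic orthogonal $\Sigma_2$ are symplectic and stable under
$\sigma$. Choose negative Lagrangians $\ell_k\subset\Sigma_k$ with
$\ell_1\cap N_-=0$, and let $\ell=\ell_1\oplus\ell_2$. Apply
(\ref{E:forms}) in $\Sigma_1$, with complement $N_-$. All singular
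values exceed $1$, so $Q_\ell|_N$ has index at least $q$. After a small
perturbation of $\ell$ we also have $\ell\cap N=0$.

Now apply (\ref{E:forms}) in $\Sigma$, with a complement containing
$N$. If $Q_\ell|_N$ has index $k$, the restriction of the bilinear form
$A$ to $N$ has $k$ singular values greater than $1$. Then $h$ is
negative definite on a $k$-dimensional subspace of $N$. Hence $k=q$.

By the homogeneous Darboux theorem, some $\chi_0$ takes $p$ to
$(0;i\,dz_n)$ and satisfies (i). It identifies $\Sigma$ with the space
of $(z',\eta)$, where $z'=(z_1,\dots,z_{n-1})$ and
$\eta=i\zeta'/\zeta_n$. As $\ell\cap N=0$, some linear symplectic map
of $\Sigma$ preserves $N$ and takes $\ell$ to $\{z'=0\}$. It changes
$\eta\,dz'$ by the differential of a quadratic form. Since
$\zeta\,dz=\zeta_n(dz_n-i\eta\,dz')$, a quadratic correction of $z_n$
lifts it to a homogeneous symplectic transformation. This lift
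preserves $\chi_0(p)$ and $\chi_0(V)$. Let $\chi$ be its composite with
$\chi_0$.

Because $\lambda\cap\ell=0$, the projection of $\chi(T^*_MX)$ to $\C^n$
has real rank $2n-1$, the largest possible for a conic Lagrangian. So
$\chi(T^*_MX)$ is the exterior conormal bundle of a domain
$\{s>\Phi\}$ with $\Phi(0)=0$ and $d\Phi(0)=0$. The Hessian of $\Phi$
in $z'$ is the form $Q$. Thus $H>0$ gives (ii), and the index of
$Q_\ell|_N$ gives (iii).
\end{proof}

Fix any $\chi$ as in Lemma \ref{L:model}, and set $\rho=s-\Phi$. Let
$K^*$ be the complex of forms in $dt_1,\dots,dt_d$ with coefficients in
$\sha^*$ and differential $d_t=\sum dt_k\wedge\partial_{t_k}$. Let
$K^\omega$ be the same complex with coefficients in $\sho_{\C^n,0}$; it
is exact in positive degrees. By (\ref{E:L}) and Theorem \ref{T:qct},
\begin{equation}\label{E:K}
E^j_*\simeq H^j(K^*/K^\omega)\ \text{ for all $j$},\qquad
E^j_*\simeq H^j(K^*)\ \text{ for $j\geq1$}.
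\end{equation}

\begin{proposition}\label{P:classes}
For each $j\geq1$ we have
$E^j_\infty=0\Leftrightarrow E^j_t=0\Rightarrow E^j=0$.
\end{proposition}

\begin{proof}[\textbf{Proof}]
All forms below have holomorphic coefficients, and ``closed'' refers to
$d_t$. Set $P_r=\{|(t,b)|<r,\ |s|<r\}$ and $\Omega_r=\Omega\cap P_r$,
with $r$ small. The operators $D=\partial_{z_n}$ and
$S_\eta\alpha(z)=\alpha(z',z_n+i\eta)$ commute with $d_t$. We write
$\eta_k=2^{-k}$.

\smallskip
\emph{(a) $E^j_\infty=0$ implies $E^j_t=0$.} Let $\alpha$ be a closed
$j$-form on $\Omega_{4r}$ which is $O(\rho^{-N})$. On $\Omega_{2r}$ set
$$I\alpha(z)=\int_{ir}^{z_n}\alpha(z',\tau)\,d\tau.$$
Since $d\Phi(0)=0$, at the point $(z',(1-\theta)z_n+i\theta r)$,
$0\leq\theta\leq1$, the function $\rho$ is at least
$c(\rho(z)+\theta r)$, with $c>0$. So $I$ is well defined. It lowers a
growth exponent $N>1$ by one, and turns an exponent $N<1$ into $0$. It
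commutes with $\partial_{z'}$, and $DI=1$. Hence, given $k$, the closed
form $\alpha_1=I^L\alpha$ has bounded derivatives up to order $k$ on
$\Omega_{2r}$ when $L$ is large.

Consider the Fr\'echet space of closed $j$-forms $\gamma$ on $\Omega_r$
with all derivatives bounded. By hypothesis it is the union, over large
integers $\nu$, of the projections of the Fr\'echet spaces of pairs
$(\gamma,\beta)$, where $\beta$ is a primitive of $\gamma$ on
$\Omega_{1/\nu}$ with all derivatives bounded. By Baire's theorem and
the open mapping theorem, one of these projections is onto and open. So
there are $r',k,C$ such that each $\gamma$ has a primitive on
$\Omega_{r'}$ bounded by $C\|\gamma\|_{C^k}$. Apply this to
$\gamma=S_\eta\alpha_1$ and let $\eta\downarrow0$. Montel's theorem
gives a bounded $\beta$ with $d_t\beta=\alpha_1$. Then $D^L\beta$ is a
temperate primitive of $\alpha$.

\smallskip
From now on assume $E^j_t=0$. The same Baire argument, applied to
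Banach spaces, gives:
\begin{itemize}
\item[(E)] for each small $r$ there are $r'<r$, $N$ and $C$ such that
every bounded closed $j$-form $\gamma$ on $\Omega_{r/2}$ has a
primitive $\beta$ on $\Omega_{r'}$ with
$|\beta|\leq C\|\gamma\|_\infty\,\rho^{-N}$.
\end{itemize}

\emph{(b) $E^j_\infty=0$.} Let $\alpha$ be closed on $\Omega_{2r}$,
with all derivatives bounded. Choose a non-decreasing sequence of
integers $L_k\to\infty$ such that
$M_k=\sum_{l\leq L_{k+1}}\|D^l\alpha\|_\infty\leq\eta_k^{-1}$ for large
$k$. The form
$$\alpha_k=\sum_{l<L_k}\frac{(-i\eta_k)^l}{l!}\,S_{\eta_k}D^l\alpha$$
is closed on $\{\rho>-\eta_k\}\cap P_r$, and $\alpha_k\to\alpha$ on
$\Omega_r$ by Taylor's formula. If $\rho(z)>-\eta_{k+1}$, then
$\alpha_k(z)$ and $\alpha_{k+1}(z)$ are the values at $z$ of Taylor
polynomials of $\alpha$ at the two ends of a vertical segment of length
$\eta_{k+1}$ contained in $\Omega$. Hence
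$$|\alpha_{k+1}-\alpha_k|\leq 2M_k(3\eta_{k+1})^{L_k}=O(\eta_k^\infty)
\quad\text{on }\{\rho>-\eta_{k+1}\}\cap P_r.$$
Apply (E) to $S_{-\eta_{k+1}}(\alpha_{k+1}-\alpha_k)$ and translate
back. For $k\geq k_0$, we get a primitive $\beta_k$ of
$\alpha_{k+1}-\alpha_k$ which is $O(\eta_k^\infty)$ on
$\{\rho>-\eta_{k+2}\}\cap P_{r'/2}$. By Cauchy's inequalities,
$\sum_{k\geq k_0}\beta_k$ converges uniformly with all derivatives on
$\Omega_{r'/4}$. Its sum is a primitive of $\alpha-\alpha_{k_0}$.
Finally $\alpha_{k_0}$ belongs to $K^\omega$, so it is exact.

\smallskip
\emph{(c) $E^j=0$.} We start with an approximation property. Let
$\gamma$ be a closed form of any degree on
$\{\rho>\eta\}\cap P_{2r}$, with $0\leq\eta<r/4$, and let $\eta'>\eta$.
Then $\gamma$ is a uniform limit on $\{\rho\geq\eta'\}\cap\bar P_r$ of
closed forms holomorphic near $\bar\Omega_r$. Indeed,
$\mu\mapsto S_\mu\gamma$ is real analytic on $[0,r/2]$, with values in
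the continuous forms on this compact set. By Hahn--Banach, $\gamma$
lies in the closed span of the $S_\mu\gamma$ with
$r/3\leq\mu\leq r/2$.

Let now $\alpha$ be a closed $j$-form on $\Omega_{2r}$. Choose closed
forms $\alpha_k$, holomorphic near $\bar\Omega_r$, with
$|\alpha-\alpha_k|\leq\eta_k^{N+1}$ on
$\{\rho\geq\eta_k\}\cap\bar P_r$. Set
$\gamma_k=\alpha_{k+1}-\alpha_k$. By (E), $\gamma_k$ has a primitive
$\beta_k'$ on $\Omega_{r'}$. By (E) applied to $S_{\eta_k}\gamma_k$,
for large $k$ it also has a primitive $\beta_k''$ on
$\{\rho>\eta_k\}\cap P_{r'/2}$, with $|\beta''_k|\leq2C\eta_k$ where
$\rho\geq2\eta_k$. Approximate the closed form $\beta_k'-\beta_k''$
within $\eta_k$ on $\{\rho\geq2\eta_k\}\cap\bar P_{r'/4}$ by a closed
form $\theta_k$ defined on $\Omega_{r'/4}$. Then
$\sum_{k\geq k_0}(\beta_k'-\theta_k)$ converges locally uniformly on
$\Omega_{r'/4}$ to a primitive of $\alpha-\alpha_{k_0}$. Again
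$\alpha_{k_0}$ is exact.
\end{proof}

We now introduce the geometric condition. Set $e=2d-q$. By Lemma
\ref{L:model} (iii) and the Morse lemma with parameters, there are real
analytic functions $(u,v)\in\R^e\times\R^q$ of $(t,b)$ such that
$(u,v,y)$ are coordinates centered at $0$ and
$$\Phi=\varphi(u,b)-|v|^2.$$
We have $\varphi(0)=0$ and $d\varphi(0)=0$. For $q=0$ one may take
$\varphi=\Phi$. Set
$$Y_\ep=\{|b|<\ep,\ |s|<\ep\},\qquad N_\ep=\{|u|<\ep\}\times Y_\ep,$$
$$\Omega'_\ep=\{(u,y)\in N_\ep;\ \varphi(u,b)<s\}.$$
We only consider $\ep$ so small that $|\varphi|<\ep/2$ on $N_\ep$. Let
$g:\R^e\times Y\to Y$ be the projection, $A_\ep(y)$ the fiber of
$\Omega'_\ep$ above $y$, and $U_\ep=g(\Omega'_\ep)$.

\begin{definition}
Condition $(\Psi)$ holds if for each small $\ep>0$ there is
$0<\delta<\ep$ such that:

$(\Psi_1)$ the map
$\widetilde H_j(A_\delta(y))\to\widetilde H_j(A_\ep(y))$ is zero for
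all $y\in U_\delta$ and $j\geq0$;

$(\Psi_2)$ there is a pseudoconvex open set $W$ with
$U_\delta\subset W\subset U_\ep$.
\end{definition}

Consider the $\R$-constructible complex with compact support
$$G_\ep=Rg_!\C_{\Omega'_\ep}[e].$$
By Poincar\'e duality, $H^{-j}(G_\ep)_y\simeq H_j(A_\ep(y))$. So $G_\ep$
is concentrated in degrees $[-e,0]$. For $\delta<\ep$, the natural
morphism $G_\delta\to G_\ep$ induces on stalks the maps given by the
inclusions $A_\delta(y)\subset A_\ep(y)$. By adjunction,
\begin{equation}\label{E:G}
\RHom(G_\ep,\sho_Y)\simeq R\Gamma(\Omega'_\ep;g^{-1}\sho_Y).
\end{equation}

\begin{proposition}\label{P:reduction}
(i) $\sho^t(U_\ep)\subset\Hom(G_\ep,\sho^t_Y)\subset
\Hom(G_\ep,\sho_Y)=\sho(U_\ep)$.

(ii) $E^j_\natural=0$ for $j<q$, and
$$E^q_\natural\simeq\Big(\varinjlim_\ep\Hom(G_\ep,\sho_Y^\natural)\Big)
\Big/\sho_{Y,0},\qquad
E^{q+k}_\natural\simeq\varinjlim_\ep\Ext^k(G_\ep,\sho_Y^\natural)
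\quad(k\geq1).$$

(iii) If $k\geq1$ and $E^{q+k}=0$, then for each $\ep$ there is
$\delta<\ep$ such that
$\Ext^k(G_\ep,\sho_Y)\to\Ext^k(G_\delta,\sho_Y)$ is zero.
\end{proposition}

\begin{proof}[\textbf{Proof}]
(i) By (\ref{E:G}), an element of $\Hom(G_\ep,\sho_Y)$ is a function
$h(u,y)$ on $\Omega'_\ep$ which is locally a holomorphic function of
$y$ alone. It does not depend on $u$ when $s>\ep/2$, for then
$A_\ep(y)$ is a ball. Given $u,u'$, the set of $y\in Y_\ep$ with
$s>\max(\varphi(u,b),\varphi(u',b))$ is connected and contains
$Y_\ep\cap\{s>\ep/2\}$. So $h(u,y)=h(u',y)$ on this set, and
$h\in\sho(U_\ep)$. The first inclusion comes from the trace morphism
$G_\ep\to\C_{U_\ep}$. The second holds because
$\Hom(G_\ep,\sho_Y^t)=\Hom(H^0G_\ep,H^0\sho_Y^t)$.

(ii) Let $Z=\{\rho\leq0\}$. For a small subanalytic open neighborhood
$B$ of $0$ in $\C^n$, set
$$F^j(B)=\Ext^{j+1}(\C_{Z\cap B},f^{-1}\sho_Y^\natural).$$
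If $B$ is a ball, then $B$ and $\Omega\cap B$ are pseudoconvex. By
Lemma \ref{L:L2}, the cohomology of $f^{-1}\sho_Y^\natural$ on each of
them is that of the $d_t$-complex of sections of $\sho^\natural$.
Together with (\ref{E:K}), this gives
\begin{equation}\label{E:F}
E^j_\natural\simeq\varinjlim_B F^j(B),\qquad
F^j(B)\simeq H^j(\Omega\cap B;f^{-1}\sho_Y^\natural)
\quad\text{($B$ a ball, $j\geq1$).}
\end{equation}

The sets $B_\ep=\{(u,y)\in N_\ep,\ |v|^2<2\ep\}$ form another basis of
neighborhoods of $0$. In $B_\ep$, the set $Z$ is given by
$|v|^2\leq\varphi-s$, and $\varphi-s<3\ep/2$. So $Z\cap B_\ep$ projects
properly onto $Z'_\ep=N_\ep\setminus\Omega'_\ep$, and the fibers are
closed balls or points. Thus
$Rf_!\C_{Z\cap B_\ep}\simeq Rg_!\C_{Z'_\ep}$, compatibly with
decreasing $\ep$. Since $2d=e+q$, (\ref{E:adj}) gives
$$F^{q+k}(B_\ep)\simeq\Ext^{k+1}(Rg_!\C_{Z'_\ep}[e],\sho_Y^\natural).$$
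The triangle $G_\ep\to\C_{Y_\ep}\to Rg_!\C_{Z'_\ep}[e]\xrightarrow{+1}$
now yields the exact sequence
$$H^k(Y_\ep;\sho^\natural)\to\Ext^k(G_\ep,\sho^\natural)\to
F^{q+k}(B_\ep)\to H^{k+1}(Y_\ep;\sho^\natural)\to
\Ext^{k+1}(G_\ep,\sho^\natural).$$
Here $H^k(Y_\ep;\sho^\natural)=0$ for $k\neq0$, and
$\Ext^k(G_\ep,\sho^\natural)=0$ for $k<0$. The map
$\sho^\natural(Y_\ep)\to\Hom(G_\ep,\sho^\natural)$ is injective by (i).
This proves (ii), and shows that
$F^{q+k}(B_\ep)\simeq\Ext^k(G_\ep,\sho^\natural)$ for $k\geq1$.

(iii) Choose a ball $B\subset B_\ep$. The closed holomorphic
$(q+k)$-forms on $\Omega\cap B$ form a Fr\'echet space, and each of
them becomes exact on some smaller ball. By the Baire argument used in
Proposition \ref{P:classes}, a single ball $B'$ works for all of them.
By (\ref{E:F}), $F^{q+k}(B)\to F^{q+k}(B')$ is zero. Take $\delta$ with
$B_\delta\subset B'$.
\end{proof}

The next lemma says that the envelope of holomorphy of $U_\ep$ has only
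one sheet. Its proof adapts the Cartan--Thullen argument.

\begin{lemma}\label{L:hull}
There is a connected pseudoconvex open set $W_\ep$, with
$U_\ep\subset W_\ep\subset Y_\ep$, to which every holomorphic function
on $U_\ep$ extends.
\end{lemma}

\begin{proof}[\textbf{Proof}]
Set $\Pi=\{|b|<\ep\}\subset Y$, $\Pi_+=\Pi\cap\{s>\ep/2\}$ and
$\nu=(0,\dots,0,i)$. Call an open set $U$ \emph{upper} if
$\Pi_+\subset U\subset\Pi$ and $U+\mu\nu\subset U$ for all $\mu\geq0$.
Upper sets are connected, and the intersection of two of them is upper.
The set $U_\ep\cup\Pi_+$ is upper. Hence there is a largest upper set
$\widehat U$ to which all holomorphic functions on $U_\ep\cup\Pi_+$
extend.

Let $K\subset\widehat U$ be compact, and let $\Delta$ be an open
polydisc centered at $0$ with $K+\bar\Delta\subset\widehat U$. Let $a$
belong to the $\sho(\widehat U)$-hull of $K$, and let
$h\in\sho(\widehat U)$. For $\mu\geq0$, each derivative of
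$h(\cdot+\mu\nu)$ is bounded at $a$ by its supremum on $K$. So the
Taylor series of $h$ at $a+\mu\nu$ converges on $a+\mu\nu+\Delta$.
These series agree with $h$ near the ray, and glue to a holomorphic
function on the convex set $\Gamma=a+\R_{\geq0}\nu+\Delta$.

As $a$ lies in the convex hull of $K$, we have $\Gamma\subset\Pi$. The
set $\Gamma\cap\widehat U$ is connected, since each of its points can
be moved upwards into $\Gamma\cap\Pi_+$. So $h$ extends to the upper
set $\widehat U\cup\Gamma$. By maximality,
$a+\Delta\subset\widehat U$. The hull of $K$ is therefore compact, and
$\widehat U$ is pseudoconvex.

Set $W_\ep=\widehat U\cap Y_\ep$, which is pseudoconvex and connected.
Let $h\in\sho(U_\ep)$. Solving a Cousin problem on $\Pi$, write
$h=h_1+h_2$ on $\Pi\cap\{\ep/2<s<\ep\}$, with $h_1$ holomorphic on
$\Pi\cap\{s<\ep\}$ and $h_2$ holomorphic on $\Pi_+$. Then $h_2$ extends
by $h-h_1$ to $U_\ep\cup\Pi_+$, hence to $\widehat U$. So $h$ extends
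to $W_\ep$.
\end{proof}

\begin{proposition}\label{P:nec}
If $E^j=0$ for all $j>q$, then $(\Psi)$ holds.
\end{proposition}

\begin{proof}[\textbf{Proof}]
Let $R=\C[y_1,\dots,y_m]$, and regard
$C_\ep=R\Gamma(\Omega'_\ep;g^{-1}\sho_Y)$ as an object of $D^b(R)$. It
is concentrated in degrees $[0,e+2m]$, and $H^0(C_\ep)=\sho(U_\ep)$.
For $a\in Y$ let $k_a=R/(y-a)$. The Koszul complex of $y-a$ on $\sho_Y$
is a resolution of the skyscraper sheaf $\C_{\{a\}}$. Therefore
\begin{equation}\label{E:fiber}
C_\ep\otimes^L_Rk_a\simeq R\Gamma(\Omega'_\ep;g^{-1}\C_{\{a\}})
\simeq R\Gamma(A_\ep(a);\C),
\end{equation}
compatibly with restrictions.

Fix $\ep$. By Proposition \ref{P:reduction} (iii), (\ref{E:G}) and (N),
there is $\delta<\ep$ such that
$\tau^{\geq1}C_\ep\to\tau^{\geq1}C_\delta$ is zero in $D^b(R)$. So the
restriction morphism factors in $D^b(R)$ as
$$C_\ep\xrightarrow{\ \kappa\ }\sho(U_\delta)\longrightarrow C_\delta,$$
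and $H^0(\kappa)$ is the restriction $\sho(U_\ep)\to\sho(U_\delta)$.
By (\ref{E:fiber}), for every $a\in Y$ we obtain a factorization
$$R\Gamma(A_\ep(a);\C)\to\sho(U_\delta)\otimes^L_Rk_a\to
R\Gamma(A_\delta(a);\C).$$

Let $a\in U_\delta$. The middle term is in degrees $\leq0$, so the
composite is zero on $H^j$ for $j>0$. On $H^0$ the second arrow sends
the class of $h$ to the constant function $h(a)$. Thus the composite is
zero on reduced cohomology, and $(\Psi_1)$ follows by duality.

Let $a\notin U_\ep$. The first term is zero, so
$\kappa\otimes^Lk_a=0$. Composing with $\sho(U_\ep)\to C_\ep$, we see
that $\sho(U_\ep)\otimes_Rk_a\to\sho(U_\delta)\otimes_Rk_a$ is zero.
Applied to the function $1$, this gives $h_k\in\sho(U_\delta)$ with
$$\sum_k(y_k-a_k)h_k=1.$$
By Lemma \ref{L:hull} this identity extends to $W_\delta$, and so
$a\notin W_\delta$. Hence $U_\delta\subset W_\delta\subset U_\ep$,
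which is $(\Psi_2)$.
\end{proof}

\begin{proposition}\label{P:suf}
If $(\Psi)$ holds, then $E^j_\natural=0$ for $j>q$, and
$$E^q_\natural\simeq\big(\varinjlim_\ep\sho^\natural(U_\ep)\big)/\sho_{Y,0}.$$
\end{proposition}

\begin{proof}[\textbf{Proof}]
Choose $\ep_k\downarrow0$ such that $(\Psi_1)$ and $(\Psi_2)$ hold for
each pair $\ep_{k+1}<\ep_k$. Complete the trace morphisms to triangles
$$J_k\to G_{\ep_k}\to\C_{U_{\ep_k}}\xrightarrow{+1},$$
and the natural transition maps to morphisms of triangles. The trace is
surjective on $H^0$. So $J_k$ is concentrated in degrees $[-e,0]$, and
the stalk of $H^{-j}J_k$ at $y$ is $\widetilde H_j(A_{\ep_k}(y))$ for
$y\in U_{\ep_k}$ and zero elsewhere.

By $(\Psi_1)$, each $J_{k+1}\to J_k$ is zero on cohomology sheaves. By
(N), $J_{k+e+1}\to J_k$ is zero in $D^b(\C_Y)$, hence also in the
derived category of ind-sheaves. It follows that, for all $j$,
$$\varinjlim_kH^j(U_{\ep_k};\sho^\natural_Y)\xrightarrow{\ \sim\ }
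\varinjlim_k\Ext^j(G_{\ep_k},\sho_Y^\natural).$$
The sets $U_{\ep_k}$ are bounded and subanalytic. By $(\Psi_2)$ and
Lemma \ref{L:L2} (i), the left side vanishes for $j>0$. We conclude by
Proposition \ref{P:reduction} (ii).
\end{proof}

\begin{theorem}\label{T:main}
Let $\shm$ have simple characteristics along a regular involutive
manifold $V$, let $p\in V\cap T^*_MX$, and let $q$ be the index of the
Levi form at $p$. The following conditions are equivalent:

(i) $\Ext^j_\she(\shm_p,\shc)=0$ for all $j>q$;

(ii) $\Ext^j_\she(\shm_p,\shc^t)=0$ for all $j>q$;

(iii) $\Ext^j_\she(\shm_p,\shc^\infty)=0$ for all $j>q$;

(iv) condition $(\Psi)$ holds.

\noindent In particular $(\Psi)$ depends only on the germs of $V$ and
$T^*_MX$ at $p$, and not on the choice of $\chi$ or of the coordinates
$(u,v)$.
\end{theorem}

\begin{proof}[\textbf{Proof}]
Proposition \ref{P:classes} gives
(iii)$\Leftrightarrow$(ii)$\Rightarrow$(i). Proposition \ref{P:nec}
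gives (i)$\Rightarrow$(iv), and Proposition \ref{P:suf} gives
(iv)$\Rightarrow$(ii).
\end{proof}

In the lowest degree, the comparison holds without assuming $(\Psi)$.

\begin{theorem}\label{T:low}
We have $E^q=0$ if and only if $E^q_t=0$, and this happens exactly when
$0\in W_\ep$ for all small $\ep$. If $(\Psi)$ holds, it happens exactly
when $0$ is not a local minimum of $\varphi(\cdot,0)$.
\end{theorem}

\begin{proof}[\textbf{Proof}]
By Proposition \ref{P:reduction},
$E^q_t\subset E^q=(\varinjlim\sho(U_\ep))/\sho_{Y,0}$. If $0\in W_\ep$
for all small $\ep$, both groups vanish by Lemma \ref{L:hull}. If
$0\notin W_\ep$ for some $\ep$, Lemma \ref{L:L2} (ii) gives
$h_k\in\sho^t(U_\ep)$ with $\sum y_kh_k=1$. These functions cannot all
come from $\sho_{Y,0}$, so $E^q_t\neq0$.

Under $(\Psi)$, the proof of Proposition \ref{P:nec} shows that each
$U_\ep$ contains some $W_\delta$. The condition then becomes
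$0\in U_\ep$ for all small $\ep$. This means that $\varphi(\cdot,0)$
takes negative values arbitrarily near $0$.
\end{proof}

\subsection{Application to microdifferential systems}

Say that the \emph{Poincar\'e lemma} holds in $\shc^*$ if $E^j_*=0$ for
all $j>0$. If $\shm_p=\she/\sum\she P_k$, this means that the system
$P_ku=f_k$ can be solved in $\shc^*$ whenever the $f_k$ satisfy the
compatibility conditions, and likewise for all the successive
compatibility systems.

\begin{corollary}\label{C:poincare}
The Poincar\'e lemma holds in one of $\shc$, $\shc^t$, $\shc^\infty$ if
and only if it holds in all three. If $q=0$, it is equivalent to
$(\Psi)$. If $q>0$, it holds if and only if $(\Psi)$ holds and $0$ is
not a local minimum of $\varphi(\cdot,0)$. When it holds, it also holds
in $\shc^t/\shc^\infty$.
\end{corollary}

\begin{proof}[\textbf{Proof}]
For $\shc$ and $\shc^t$, combine Proposition \ref{P:reduction} (ii)
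with Theorems \ref{T:main} and \ref{T:low}. For $\shc^\infty$ use
Proposition \ref{P:classes}. The last assertion follows from the long
exact sequence of $\Ext$ groups.
\end{proof}

For $d=1$ and $q=0$, Tr\'epreau's theorem therefore identifies our
condition with that of Nirenberg and Treves. In that case, solvability
modulo smooth functions is also a consequence of \cite{D1}.

We now allow arbitrary multiplicities, for modules regular along $V$ in
the sense of \cite{KO}.

\begin{corollary}
Assume $(\Psi)$. Let $\shn$ be a coherent $\she_X$-module regular along
$V$, and let $r\geq0$ be such that $\Ext^j_\she(\shn_p,\she)=0$ for
$j>d+r$. Then, in each of the three classes,
$$\Ext^j_\she(\shn_p,\shc^*)=0\quad\text{for $j>q+r$.}$$
\end{corollary}

\begin{proof}[\textbf{Proof}]
We work in the model. The endomorphisms of $\shl$ are given by the
right action of the stalk $\she'$ of $\she_Y$, a Noetherian ring of
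finite global dimension. The modules $\shl$ and
$\shl^\vee=\Ext^d_\she(\shl,\she)$ are faithfully flat over $\she'$,
and $\Ext^j_\she(\shl,\she)=0$ for $j\neq d$ \cite{SKK,S}. By \cite{KO}
(see \cite[\S7]{KMS}), $\shn_p$ is the cokernel of a morphism between
finite direct sums of copies of $\shl$. So
$\shn_p\simeq\shl\otimes_{\she'}N'$, with $N'$ finitely generated. A
free resolution of $N'$ gives
$$\Ext^{d+k}_\she(\shn_p,\she)\simeq
\Ext^k_{\she'}(N',\she')\otimes_{\she'}\shl^\vee.$$
Hence $N'$ has projective dimension at most $r$. Thus $\shn_p$ has a
resolution of length $r$ by direct summands of finite sums of copies of
$\shl$, and Theorem \ref{T:main} applies to each term.
\end{proof}

\subsection{Examples}

Every strictly pseudoconvex real analytic germ $\{s>\Phi\}$ comes from
a pair $(V,p)$, since its conormal bundle is contact equivalent to
$T^*_MX$ \cite{K}. In the three examples below, (\ref{E:forms}) shows
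that $q=0$, so we may take $\varphi=\Phi$.

\smallskip
(a) Suppose that $\Phi$ is convex. Then all the sets $A_\ep(y)$ and
$U_\ep$ are convex, so $(\Psi)$ holds. This applies, for any $d$, to
$$\Phi=|\Im z'|^2+\sum_k l_k(\Re z')^{2m_k},$$
for any finite family of real linear forms $l_k$ and positive integers
$m_k$. The intersection of $V$ with $T^*_MX$ need not be clean.

\smallskip
(b) Let $m=1$ and $\Phi=|\Im t|^2-|\Re t|^4$. Condition $(\Psi_2)$
holds, since every open subset of $\C$ is pseudoconvex. The set
$A_\ep(0)$ avoids $\{\Re t=0\}$ and contains all small real spheres
centered at $0$. So $(\Psi_1)$ fails in degree $d-1$.

\smallskip
(c) Let $d=1$, $m=2$ and $\Phi=|t-\bar y_1|^2-|y_1|^4$. The sets
$A_\ep(y)$ are convex, so $(\Psi_1)$ holds. Here
$U_\ep=Y_\ep\cap\{s>-|y_1|^4\}$ does not contain $0$. The continuity
principle, applied to the discs $\{y_2=i\mu,\ |y_1|\leq\delta/2\}$ as
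$\mu\downarrow0$, shows that any pseudoconvex open set containing
$U_\delta$ contains $0$. So $(\Psi_2)$ fails.

\smallskip
Thus neither half of $(\Psi)$ can be omitted.

\end{document}
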